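\documentclass[11pt,a4paper]{amsart}
\usepackage[centering,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\Av}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Sob}{\mathcal{S}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Sf}{\mathfrak{S}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\bT}{\mathbf{T}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{conjecture}[equation]{Conjecture}
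\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{On the Random Wave Conjecture for Hilbert Modular Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that real-valued dihedral Maa\ss{} forms on a Hilbert modular variety have Gaussian fourth moment in the large eigenvalue limit, and that their mass equidistributes in almost every polydisc down to the Planck scale. Both results hold with a power saving, over any totally real field and at any fixed level, with no restriction on the relative sizes of the spectral parameters. Over a field of degree $d$, four waves can resonate in $3^d$ ways. The main point is that only three of these contribute, which we deduce from a bound for a mixed moment of $L$-functions over lopsided spectral boxes.
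\end{abstract}

\maketitle

\section{Introduction}

Berry's model \cite{Ber77} predicts that highly excited eigenfunctions of a chaotic system have the value distribution of a Gaussian field. On arithmetic surfaces, the prediction for the fourth moment is now a theorem in several cases. We prove it in higher dimension and higher rank, namely for dihedral Maa\ss{} forms on Hilbert modular varieties, along with a companion statement about the distribution of mass at small scales.

\subsection{The Fourth Moment on a Hilbert Modular Variety}

Fix a totally real field $F$ of degree $d$, with real places $v = 1,\ldots,d$, and a nonzero integral ideal $\nf$. Let $\Gamma \subset \SL_2(\mathcal{O}_F)$ and $U \subset \GL_2(\widehat{\mathcal{O}}_F)$ be the principal congruence subgroups of level $\nf$, and let $\mu$ be the invariant probability measure on $X = \Gamma \backslash \Hb^d$.

By a \emph{Hecke--Maa\ss{} form} on $X$, we mean the restriction $\phi$ to $\SL_2(\R)^d$ of a vector $\varphi$ in a cuspidal automorphic representation $\pi$ of $\GL_2(\A_F)$ that is fixed by $U$, by $\SO(2)^d$, and by the archimedean centre. We always normalise $\int_X |\phi|^2 \, d\mu = 1$. Such a form is an eigenfunction of the Laplacian in each variable $z_v$, with eigenvalue $1/4 + t_v^2$. We put
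\[T_v = \max\left\{1, \frac{|t_v|}{2\pi}\right\}, \qquad T = \prod_v T_v,\]
so that $T \to \infty$ precisely when the Laplacian eigenvalue of $\phi$ on $X$ tends to infinity. The Gaussian moments conjecture (cf.~\cite[Conjecture 1.1]{Hum18}) predicts the following.

\begin{conjecture}
\label{conj4}
For real-valued Hecke--Maa\ss{} forms $\phi$ and fixed $\Psi \in C_b(X)$,
\[\lim_{T \to \infty} \int_X \Psi \phi^4 \, d\mu = 3 \int_X \Psi \, d\mu.\]
\end{conjecture}

Much is known when $d = 1$. For $\Psi = 1$, Buttcane and Khan \cite{BK17} proved this at level one under the generalised Lindel\"{o}f hypothesis, and Djankovi\'{c} and Khan \cite{DK20} proved a regularised analogue for Eisenstein series. For dihedral newforms, Luo \cite{Luo14} obtained the upper bound $O(T^{\e})$, and Humphries and Khan \cite{HK20} obtained the asymptotic formula with a power saving. Ki \cite{Ki23} proved the upper bound $O(T^{\e})$ for all forms of level one, and the recent preprint \cite{RW26} establishes Conjecture \ref{conj4} on the modular surface.

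For $d \geq 2$, the second moment is governed by arithmetic quantum unique ergodicity \cite{Lin06,SS22}, but we know of no sequence of cusp forms for which Conjecture \ref{conj4} has been proven. Here the constant $3$ must depend on the irreducibility of the lattice. Indeed, on a product of $d$ surfaces, products of the forms in \cite{HK20} have fourth moment tending to $3^d$.

\subsection{Mass Equidistribution in Shrinking Polydiscs}

For $R \in (0,1]^d$, let $(\Av_R f)(w)$ be the mean of a function $f$ over the product of the hyperbolic discs of radius $R_v$ about $w_v$, and let
\[\Var(\phi;R) = \int_X \left(\Av_R |\phi|^2 - 1\right)^2 \, d\mu.\]
If this tends to zero, then the mass of $\phi$ is asymptotically uniform in all such polydiscs whose centre lies outside a set of measure $o(1)$. The wavelength of $\phi$ in the variable $z_v$ is about $1/T_v$, which is the Planck scale. One expects that averaging over many wavelengths in a single variable is enough.

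\begin{conjecture}
\label{conjP}
Fix $\alpha > 0$. If $R_v T_v \geq T^{\alpha}$ for at least one $v$, then $\Var(\phi;R) \to 0$ as $T \to \infty$.
\end{conjecture}

For $d = 1$, Humphries \cite{Hum18} proved this at level one under the generalised Lindel\"{o}f hypothesis, and Humphries and Khan \cite{HK20} proved it for dihedral newforms.

\subsection{Results}

We call $\phi$ \emph{dihedral} if $\pi$ is automorphically induced from a Hecke character $\psi$ of a quadratic extension $E/F$. Then $E$ is totally real and we may take each $t_v \geq 0$. We prove both conjectures for these forms.

\begin{theorem}
\label{thm4}
There exists $\delta > 0$, depending only on $F$, such that every real-valued dihedral form $\phi$ on $X$ satisfies
\[\int_X \Psi \phi^4 \, d\mu = 3 \int_X \Psi \, d\mu + O_{F,\nf,\Psi}(T^{-\delta})\]
for $\Psi = 1$ and for each $\Psi \in C_c^{\infty}(X)$. In particular, Conjecture \ref{conj4} holds for dihedral forms.
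\end{theorem}

\begin{theorem}
\label{thmP}
For each $\alpha > 0$, there exists $\delta > 0$, depending only on $F$ and $\alpha$, such that every real-valued dihedral form $\phi$ on $X$ satisfies
\[\Var(\phi;R) \ll_{F,\nf,\alpha} T^{-\delta}\]
whenever $R \in (0,1]^d$ and $R_v T_v \geq T^{\alpha}$ for at least one $v$.
\end{theorem}

Such forms exist over every $F$. Given a totally real quadratic extension $E/F$, the characters $\psi$ that are trivial on $\A_F^{\times}$ and of bounded conductor have archimedean parameters filling out a lattice of rank $d$. Their inductions are stable under complex conjugation, and so they give real-valued forms for a suitable $\nf$.

\begin{remark}
The case $d \geq 2$ is the new one. Any subset of the parameters $t_v$ may remain bounded, and the others may grow at unrelated rates. We have not tried to make $\delta$ explicit. We do not settle either conjecture for nondihedral forms; see Section \ref{subconvexsect}.
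\end{remark}

\subsection*{Notation}

We embed $F$ in $\R^d$. Products and quotients of vectors are taken coordinatewise, and we write
\[\bT = (T_1,\ldots,T_d), \qquad N(x) = \prod_v |x_v|, \qquad \BB(H) = \{x \in \R^d : |x_v| \leq H_v \text{ for all } v\}.\]
On $\Hb^d$, we use the measure $d\nu = N(y)^{-2} \, dx \, dy$. We put $e(x) = e^{2\pi i x}$ and $\widehat{f}(\theta) = \int f(x) e(-x \cdot \theta) \, dx$; for a function on a discrete set, the integral is replaced by a sum.

We assume that $T$ is large and set $P = T^{\beta}$, where $\beta > 0$ is a small constant chosen last. The letter $C$ denotes constants, not always the same, that depend only on $F$ and \emph{never on $\beta$}. We write $A \lesssim B$ for $A \ll P^C B$. The letter $\e$ denotes arbitrarily small positive constants, again not always the same. Implied constants may depend on $F$, $\nf$, $\beta$, and $\e$. A quantity is \emph{negligible} if it is $O_A(T^{-A})$ for all $A$.

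\subsection{Elements of the Proofs}

From now on, $\phi$ is real-valued and dihedral. Its Fourier expansion is
\begin{equation}
\label{Fourier}
\phi(x + iy) = \left(\frac{N(y)}{T}\right)^{1/2} \sum_{n \in \Lambda} \lambda(n) e(n \cdot x) \prod_v \kappa_v\left(\frac{n_v y_v}{T_v}\right).
\end{equation}
Here $\Lambda$ is a fixed fractional ideal and $\kappa_v(u)$ is the positive multiple of $K_{it_v}(2\pi T_v |u|)$ for which $\int_{\R} \kappa_v^2 = 1$. As explained in Appendix \ref{normsect},
\begin{equation}
\label{lambdabound}
\lambda(0) = 0, \qquad \lambda(-n) = \overline{\lambda(n)}, \qquad \lambda(n) \ll (T N(n))^{\e}.
\end{equation}
The spherical function attached to $\phi$, evaluated at a horizontal displacement $s \in \R^d$, is
\[\Theta(s) = \prod_v \int_{\R} \kappa_v(u)^2 e(T_v s_v u) \, du = \prod_v P_{-\frac{1}{2} + it_v}\left(1 + \frac{s_v^2}{2}\right).\]

Both theorems come from a chain of three propositions. The first is an instance of Wick's formula for a Gaussian field with covariance $\Theta$. Call $\Psi \in C_c^{\infty}(\Hb^d)$ \emph{$Z$-regular} if it is supported where $|x_v| \leq Z$ and $1/Z \leq y_v \leq Z$ for all $v$, and its derivatives of order $j$ are $O_j(Z^j)$.

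\begin{proposition}
\label{Wickprop}
Let $\beta$ be sufficiently small in terms of $F$, and let $2 \leq Z \leq P$. For $Z$-regular $\Psi$ and $s \in \BB(P/\bT)$,
\[\int_{\Hb^d} \Psi(z) \phi(z)^2 \phi(z + s)^2 \, d\nu(z) = \int_{\Hb^d} \Psi(z) \left(1 + 2\Theta(s/y)^2\right) d\nu(z) + O\left(Z^C P^{-1/9}\right).\]
\end{proposition}

Its arithmetic input is a mean square bound for shifted convolution sums. Let $\omega(n) = \prod_v \omega_0(n_v/T_v)$, where $\omega_0 : \R \to [0,1]$ is smooth and even, equals $1$ for $P^{-3} \leq |u| \leq P^3$, vanishes unless $P^{-3}/2 \leq |u| \leq 2P^3$, and satisfies $u^j \omega_0^{(j)}(u) \ll_j 1$. Put $\lambda_0 = \lambda \omega$ and
\[G_h(a) = \lambda_0\left(\frac{h}{2} + a\right) \lambda_0\left(\frac{h}{2} - a\right) = \lambda_0\left(a + \frac{h}{2}\right) \overline{\lambda_0\left(a - \frac{h}{2}\right)} \qquad \left(h \in \Lambda, \ a \in \Lambda + \frac{h}{2}\right).\]
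We consider vectors $K$ satisfying
\begin{equation}
\label{Kcond}
1 \leq K_v \leq T_v \quad \text{for all $v$}, \qquad N(K) \leq T^{1/2}.
\end{equation}

\begin{proposition}
\label{shiftprop}
There exists $\delta_1 \in (0,1)$, depending only on $F$, such that for each constant $C$ and all $K$ as in \eqref{Kcond},
\[\sum_{h \in \Lambda \cap \BB(P^C K)} \int_{\BB(P^C K/\bT)} \left|\widehat{G_h}(\theta) - 1_{h = 0} \, \widehat{\omega^2}(\theta)\right|^2 \, d\theta \lesssim N(K) T^{1 - \delta_1}.\]
\end{proposition}

This in turn rests on a bound for a moment of $L$-functions. Let $\sigma$ run over the cuspidal and unitary Eisenstein representations of $\PGL_2(\A_F)$ having a $U$-fixed vector, with spectral measure $d\sigma$. Write the Casimir eigenvalue of $\sigma_v$ as $1/4 + t_{\sigma,v}^2$, also for discrete series, and put $c_v(\sigma) = 1 + |t_{\sigma,v}|$ and $c(\sigma) = \prod_v c_v(\sigma)$. Let $\eta$ be the quadratic character of $E/F$, and let $\Omega$ be the quotient of $\psi$ by its Galois conjugate. With $\sigma_E$ denoting base change,
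\[L(s,\pi \otimes \widetilde{\pi} \otimes \sigma) = L(s,\sigma) L(s,\sigma \otimes \eta) L(s,\sigma_E \otimes \Omega).\]
All $L$-functions are written without archimedean factors. Let $L^{\ast}(1,\ad \sigma)$ be $L(1,\ad \sigma)$ for cuspidal $\sigma$ and $|L(1,\chi^2)|^2$ for $\sigma = \chi \boxplus \chi^{-1}$, and define
\[\LL(\sigma) = \frac{\left|L\left(\frac{1}{2},\sigma\right) L\left(\frac{1}{2},\sigma \otimes \eta\right) L\left(\frac{1}{2},\sigma_E \otimes \Omega\right)\right|}{L^{\ast}(1,\ad \sigma)}.\]

\begin{proposition}
\label{momentprop}
There exists $\delta_1 \in (0,1)$, depending only on $F$, such that for all $K$ as in \eqref{Kcond},
\[\int\limits_{c_v(\sigma) \leq T^{\delta_1} K_v \text{ for all } v} \frac{\LL(\sigma)}{c(\sigma)} \, d\sigma \ll T^{1 - \delta_1}.\]
\end{proposition}

\subsection{A Sketch of the Proofs and the Structure of the Paper}

The theorems are deduced from Proposition \ref{Wickprop} in Section \ref{thmsect}, with the help of an upper bound proven in Section \ref{uppersect}.

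Inserting \eqref{Fourier} into the fourth moment gives a sum of $\lambda(n_1) \lambda(n_2) \lambda(n_3) \lambda(n_4)$ over quadruples whose sum is essentially zero. In Section \ref{Wicksect}, we show that the oscillation of the Bessel functions confines
\[h_1 = n_2 + n_3, \qquad h_2 = n_1 + n_3, \qquad h_3 = n_1 + n_2\]
to boxes $\BB(H_1)$, $\BB(H_2)$, $\BB(H_3)$ with $H_{1,v} H_{2,v} H_{3,v} = T_v^2$. The three diagonals $h_i = 0$ produce the main term. The trivial bound for every choice of boxes is as large as this main term, so any power saving suffices.

The choice of which $h_i$ is small can be made independently at each place. For example, if $d = 2$, one meets $H_1 = (1,T_2)$ and $H_2 = (T_1,1)$. Such mixed pairings have no analogue on surfaces. In Section \ref{quadsect}, we use the Cauchy--Schwarz inequality to rearrange the boxes so that $H_3 = \bT$, while keeping both $N(H_1)$ and $N(H_2)$ large. Their product is then $T$, so one of them is at most $T^{1/2}$ and Proposition \ref{shiftprop} applies. This is why \eqref{Kcond} must allow boxes with $K_v$ far larger than $T_v^{1/2}$ at some places.

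Proposition \ref{shiftprop} is deduced from Proposition \ref{momentprop} in Section \ref{shiftsect} by means of the Watson--Ichino formula. In Section \ref{firstsect}, we bound the first moment of $L(1/2,\sigma_E \otimes \Omega)$ over lopsided boxes, and Proposition \ref{momentprop} follows in Section \ref{momentsect}. The standard results that we quote are collected in Appendix \ref{appendix}.

\subsection{Related Methods}

The argument of Section \ref{uppersect} is that of Ki \cite{Ki23}, adapted to $d$ variables. The pairing of directions on a surface also plays a role in \cite{RW26}. The proof of Proposition \ref{momentprop} uses a strategy of Humphries and Khan \cite{HK20}: bound two of the three $L$-values by subconvexity and estimate the first moment of the remaining nonnegative one. The symmetry between $H_1$ and $H_2$ does the work that spectral reciprocity does in their paper.

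The Sobolev argument in Section \ref{shiftsect} is the relative trace method of Bernstein and Reznikov \cite{BR02}, and the use of Kirillov models for shifted convolution sums follows Blomer and Harcos \cite{BH10}. The disappearance of the off-diagonal terms in Section \ref{firstsect} is the familiar stability of the relative trace formula for tori, as in \cite{FW09}. The rearrangement in Section \ref{quadsect} is in the spirit of the inequalities for uniformity norms in \cite{Gow01}.

\subsection{Connections to Subconvexity}
\label{subconvexsect}

Retaining a single $\sigma$ in Proposition \ref{momentprop} gives a subconvex bound for $L(1/2,\pi \otimes \widetilde{\pi} \otimes \sigma)$, and hence quantum unique ergodicity with a power saving. We rely on the factorisation of this $L$-function to obtain it. For general forms on the modular surface, the recent work on effective equidistribution gives a logarithmic saving \cite{Zen26}, which could not absorb the factors $T^{\e}$ lost below.

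\section{Proofs of Theorems \ref{thm4} and \ref{thmP}}
\label{thmsect}

By reduction theory, there are $g_1,\ldots,g_J \in \SL_2(F)$ such that every point of $\Hb^d$ is $\Gamma$-equivalent to some $g_j z$ with $N(y) \gg 1$. The stabiliser of each cusp contains a lattice of translations and acts on $y$ through a finite index group of units. We may therefore take $z$ to lie in
\[\Sf = \bigcup_{\rho \geq 0} \left\{x + iy : |x_v| \leq c, \ c^{-1} T_v^{\rho} \leq y_v \leq c T_v^{\rho} \text{ for all } v\right\},\]
where $c$ depends only on $F$ and $\nf$. Each $\phi_j = \phi \circ g_j$ is a normalised real-valued dihedral form whose level depends only on $F$ and $\nf$.

Let $\Sf(Y)$ be the part of $\Sf$ with $N(y) \leq Y$, where $2 \leq Y \leq T$. For $N(y) > T^{1 + \e}$, we have $\phi_j(z) \ll_A N(y)^{-A}$ by \eqref{Besselcrude}, since $N(n) \gg 1$ for nonzero $n \in \Lambda$. The rest of $\Sf \setminus \Sf(Y)$ is covered by $O(\log T)$ dyadic boxes, so Lemma \ref{upperlemma} gives
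\begin{equation}
\label{cusp}
\int_{\Sf \setminus \Sf(Y)} \left(1 + \phi_j^4\right) d\nu \ll \frac{T^{\e}}{Y}.
\end{equation}

Take a smooth nonnegative bump function $\Psi_0$ that equals $1$ within distance $2d$ of $\Sf(Y)$ and is supported within distance $3d$ of it. Let $\Xi_0(z) = \sum_j \sum_{\gamma \in \Gamma} \Psi_0(g_j^{-1} \gamma z)$. Fix a smooth function $b$ on $[0,\infty)$ with $0 \leq x b(x) \leq 1$ and $b(x) = 1/x$ for $x \geq 1$, and put $\Psi_j(z) = \Psi_0(z) b(\Xi_0(g_j z))$. The $\Psi_j$ are $Z$-regular with $Z \ll Y^C$, and
\[\Xi(z) = \sum_j \sum_{\gamma \in \Gamma} \Psi_j(g_j^{-1} \gamma z)\]
takes values in $[0,1]$ and equals $1$ within distance $2d$ of each $g_j \Sf(Y)$. In both proofs, $Y$ is a sufficiently small power of $P$.

\begin{proof}[Proof of Theorem \ref{thm4} assuming Proposition \ref{Wickprop}]
We have $\Theta(0) = 1$. A function in $C_c^{\infty}(X)$ is the periodisation of a fixed function in $C_c^{\infty}(\Hb^d)$, so this case is Proposition \ref{Wickprop} with $s = 0$. For $\Psi = 1$, unfolding $\Xi$ and applying Proposition \ref{Wickprop} to each $\phi_j$ gives
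\[\int_X \Xi \left(\phi^4 - 3\right) d\mu \ll Y^C P^{-1/9},\]
while $1 - \Xi$ contributes $O(T^{\e}/Y)$ by \eqref{cusp}. Finally, vague convergence of the measures $\phi^4 \, d\mu$ together with convergence of their total mass gives convergence against $C_b(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmP} assuming Proposition \ref{Wickprop}]
The operator $\Av_R$ is self-adjoint and preserves means, so it suffices to show that $\int_X (\Av_R \phi^2)^2 \, d\mu \leq 1 + O(T^{-\delta})$. By the Cauchy--Schwarz inequality and \eqref{cusp},
\[\int_X (1 - \Xi) \left(\Av_R \phi^2\right)^2 d\mu \leq \int_X \Av_R(1 - \Xi) \, \phi^4 \, d\mu \ll \frac{T^{\e}}{Y}.\]

Take $\beta \leq \alpha/2$ and fix $v$ with $R_v T_v \geq T^{\alpha} \geq P^2$. Let $r = P/(2T_v)$, and let $(\mathcal{H} f)(z)$ be the mean of $f(z + s)$ over vectors $s$ with $|s_v| \leq r$ and all other coordinates zero. Near the support of $\Psi_j$, the kernels of $\Av_R$ and $\Av_R \mathcal{H}$ differ only where the distance in the $v$-th factor is $R_v + O(Zr)$. By Schur's test and Lemma \ref{upperlemma},
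\[\int \Psi_j \left(\Av_R \phi_j^2\right)^2 d\nu = \int \Psi_j \left(\Av_R \mathcal{H} \phi_j^2\right)^2 d\nu + O\left(\frac{Z^C T^{\e}}{P}\right).\]
The integral on the right is at most $\int (\Av_R \Psi_j) (\mathcal{H} \phi_j^2)^2 \, d\nu$. We open up the square and apply Proposition \ref{Wickprop} to the horizontal translates of $\Av_R \Psi_j$, which are $Z^C$-regular. By \eqref{spherical}, the mean of $\Theta((s - s')/y)^2$ over $s$ and $s'$ is $O(Z^C P^{-1} \log P)$. Hence
\[\int \Psi_j \left(\Av_R \phi_j^2\right)^2 d\nu \leq \int \Psi_j \, d\nu + O\left(Y^C P^{-1/9}\right).\]
We conclude by summing over $j$ and recalling that $\Xi \leq 1$.
\end{proof}

\section{An Upper Bound for the Fourth Moment}
\label{uppersect}

Let $C_0$ be a large absolute constant, to be specified in Section \ref{Wicksect}. Call a place $v$ \emph{large} if $t_v > P^{C_0}$ and \emph{small} otherwise. Let $\kappa_v^{\flat}$ be $\kappa_v$ multiplied by an even smooth cutoff, assembled from a dyadic partition of unity in $|u|$ and in $1 - |u|$, as follows.
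\begin{itemize}
\item If $v$ is large, the cutoff equals $1$ for $1/P \leq |u| \leq 1 - 1/P$ and vanishes unless $1/(2P) \leq |u| \leq 1 - 1/(2P)$.
\item If $v$ is small, it equals $1$ for $1/P \leq |u| \leq P$ and vanishes unless $1/(2P) \leq |u| \leq 2P$.
\end{itemize}
Define $\phi^{\flat}$ by \eqref{Fourier} with $\kappa_v^{\flat}$ in place of $\kappa_v$.

\begin{lemma}
\label{upperlemma}
Let $2 \leq Z \leq P$ and $1/Z \leq Y_v \leq T_v T^{\e}$. Let $\mathcal{R}$ be the region where $x$ lies in a given translate of $[-Z,Z]^d$ and $Y_v \leq y_v \leq 2Y_v$ for all $v$. Then
\[\int_{\mathcal{R}} \phi^4 \, d\nu \ll \frac{Z^C T^{\e}}{N(Y)}.\]
If moreover $Y_v \leq Z$ for all $v$, then $\int_{\mathcal{R}} (\phi - \phi^{\flat})^4 \, d\nu \ll Z^C T^{\e} P^{-1/2}$.
\end{lemma}

\begin{proof}
Put $M_v = T_v/Y_v$. Terms in \eqref{Fourier} with $|n_v| > M_v T^{\e}$ for some $v$ are negligible. As $N(n) \gg 1$, the arguments of $\kappa_v$ in the other terms are at least $T^{-C}$ in absolute value. By Appendix \ref{Besselsect}, we may split $\kappa_v$, up to a negligible error, into $O(\log T)$ pieces $k_v$, each supported on one side of the origin and of one of the following types.
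\begin{enumerate}
\item[(a)] $t_v \leq T^{\e}$, $|u| \asymp V \ll T^{\e}$, and $k_v \ll T^{\e}$.
\item[(b)] $t_v > T^{\e}$, $|u| \asymp V$ with $|u| \leq 3/4$, and $k_v$ is one of the two terms in \eqref{WKB}, smoothly truncated.
\item[(c)] As in (b), but with $1 - |u| \asymp \Delta \geq \Delta_0$ and $|u| \geq 1/4$.
\item[(d)] $t_v > T^{\e}$, $|1 - |u|| \ll \Delta_0 = t_v^{-2/3} T^{\e/10}$, and $k_v \ll t_v^{1/6}$.
\end{enumerate}
Choose one piece at each place, and consider the integral over $\mathcal{R}$ of the fourth power of the absolute value of the corresponding part of $\phi$. We cover the range of $x$ by $O(Z^d)$ periods and smooth the range of $y$. This gives the bound
\begin{equation}
\label{trivialsum}
\frac{Z^d T^{\e}}{N(Y)} \sum_{n_1 + n_2 = n_3 + n_4} \prod_v \frac{|J_v|}{M_v^2}, \qquad J_v = \int w(y) \prod_{j = 1}^{2} k_v\left(\frac{n_{j,v} y}{M_v}\right) \prod_{j = 3}^{4} \overline{k_v\left(\frac{n_{j,v} y}{M_v}\right)} \, dy,
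\end{equation}
where the $n_j \in \Lambda$ are nonzero and $w \in C_c^{\infty}((0,\infty))$ is fixed. In all cases $J_v \ll T^{\e}$; in cases (c) and (d), this is because $y$ is confined to an interval of length $O(\Delta)$ and $O(\Delta_0)$ respectively.

Put $h = n_1 - n_3$ and $h' = n_1 - n_4$. We drop the subscript $v$ for the moment. In cases (b) and (c), the phase $\vartheta$ of $J$ is such that $y \vartheta'(y)$ is $\pm t$ times a second difference of $\sqrt{1 - u^2}$, by \eqref{Phiprime}. Thus
\[y \vartheta'(y) = \pm \frac{t h h' y^2}{M^2} \int_0^1 \int_0^1 \left(1 - \frac{(n_1 - \rho h - \rho' h')^2 y^2}{M^2}\right)^{-3/2} d\rho \, d\rho'.\]
Set $\Delta = 1$ in case (b). Then $|\vartheta'| \asymp t |hh'| M^{-2} \Delta^{-3/2}$, and each further derivative of $\vartheta'$ or of the amplitude costs $O(1/\Delta)$. By \eqref{parts}, $J$ is negligible unless $|hh'| \leq T^{\e} M^2 \Delta^{1/2}/t$. We also have $h,h' \ll \Delta M$ from the support. Since $M/t \ll Z$, the pair $(h,h')$ lies in a region meeting $O(T^{\e} Z (1 + \Delta^{1/2} M))$ unit squares. In cases (a) and (d), the support alone confines $(h,h')$ to $O((1 + VM)^2)$ and $O((1 + \Delta_0 M)^2)$ unit squares respectively.

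A unit cube contains $O(1)$ points of $\Lambda$, so the number of pairs $(h,h') \in \Lambda^2$ is bounded by the product of these local counts. A box $\BB(H)$ of any shape contains $O(N(H))$ nonzero points of $\Lambda$, so there are $O(\prod_v V_v M_v)$ choices of $n_1$, where $V_v = 1$ in cases (c) and (d). Therefore \eqref{trivialsum} is $O(Z^C T^{\e} N(Y)^{-1} \prod_v \epsilon_v)$, where
\[\epsilon_v = \begin{cases}
V_v & \text{in cases (a) and (b),} \\
M_v^{-1} + \Delta_v^{1/2} & \text{in case (c),} \\
M_v^{-1} + t_v^{-1/3} & \text{in case (d).}
\end{cases}\]
Always $\epsilon_v \ll T^{\e}$, which proves the first bound. Each part of $\phi - \phi^{\flat}$ has either a place with $V_v \ll 1/P$, or a large place in case (d) or in case (c) with $\Delta_v \ll 1/P$. At a large place, $M_v \gg t_v/Z \geq P$. So $\epsilon_v \ll P^{-1/2}$ for some $v$, which proves the second bound.
\end{proof}

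\section{Quadrilinear Sums of Fourier Coefficients}
\label{quadsect}

In this section, we assume Proposition \ref{shiftprop}. Call a triple of vectors $H = (H_1,H_2,H_3)$ a \emph{scale} if, for each $v$, one of $H_{1,v}, H_{2,v}, H_{3,v}$ equals $T_v$ and the other two are at least $1$ and have product $T_v$. A smooth function $f(h_1,h_2,h_3)$ on $(\R^d)^3$ is \emph{tame at the scale $H$} if it is supported where $h_i \in \BB(P^C H_i)$ for each $i$, and its derivatives of order $j \geq 0$ in the variables $h_{i,v}/H_{i,v}$ are $O_j(P^{C(j + 1)})$.

For $m \in \Lambda$ with all $|m_v| \leq P^2$, define
\begin{align*}
\Sigma_m(f) & = \frac{1}{T^2} \sum_{n_1 + n_2 + n_3 + n_4 = m} \lambda_0(n_1) \lambda_0(n_2) \lambda_0(n_3) \lambda_0(n_4) f(n_2 + n_3, n_1 + n_3, n_1 + n_2), \\
I_1(f) & = \frac{1}{T^2} \int_{\R^d} \int_{\R^d} \omega(a)^2 \omega(b)^2 f(0, b - a, b + a) \, da \, db.
\end{align*}
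Define $I_2(f)$ and $I_3(f)$ in the same way, with the zero in the second and third argument respectively. Both $\Sigma_m(f)$ and $\sum_i I_i(f)$ are unchanged when the arguments of $f$ are permuted. If $f$ is tame at the scale $H$, then
\begin{equation}
\label{Itrivial}
I_i(f) \lesssim \frac{1}{N(H_i)},
\end{equation}
because $N(H_1) N(H_2) N(H_3) = T^2$.

\begin{proposition}
\label{quadprop}
If $f$ is tame at some scale, then
\[\Sigma_m(f) - 1_{m = 0} \sum_{i = 1}^{3} I_i(f) \lesssim T^{-\delta_1/8}.\]
\end{proposition}

\subsection{Rearranging the Scale}

Let $f$ be tame at the scale $H$, and let $H^{-}$ and $H^{+}$ be the coordinatewise minimum and maximum of $H_2$ and $H_3$. Writing $n_2, n_3 = h/2 \pm a$ and $n_1, n_4 = (m - h)/2 \pm b$, we have
\[\Sigma_m(f) = \frac{1}{T^2} \sum_h \sum_{a,b} G_h(a) G_{m - h}(b) k_h(a,b), \qquad k_h(a,b) = f\left(h, b - a + \frac{m}{2}, b + a + \frac{m}{2}\right).\]
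Both $h$ and $m - h$ lie in $\BB(P^C H_1)$, and both $a$ and $b$ lie in $\BB(P^C H^{+})$. Let $\chi$ be any bounded function that equals $1$ on the latter box. Integration by parts shows that $\widehat{k_h}$ decays rapidly outside $\BB^{-} \times \BB^{-}$, where $\BB^{-} = \BB(P^C/H^{-})$. Up to a negligible error, Fourier inversion therefore gives
\begin{equation}
\label{bilinear}
\Sigma_m(f) = \frac{1}{T^2} \sum_h \int_{\BB^{-}} \int_{\BB^{-}} \widehat{k_h}(-\theta,-\theta') \, \widehat{\chi G_h}(\theta) \, \widehat{\chi G_{m - h}}(\theta') \, d\theta \, d\theta'.
\end{equation}
By Schur's test, the integral operator on $L^2(\R^d)$ with kernel $k_h$ has norm $\lesssim N(H^{-})$. The same is then true of $\widehat{k_h}$. So, again up to a negligible error,
\begin{equation}
\label{CS}
\Sigma_m(f) \lesssim \frac{N(H^{-})}{T^2} \sum_{h \in \Lambda \cap \BB(P^C H_1)} \int_{\BB^{-}} \left|\widehat{\chi G_h}(\theta)\right|^2 d\theta.
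\end{equation}

\begin{lemma}
\label{sortlemma}
There is a function $f'$, tame at the scale $(H_1,H^{-},H^{+})$, such that $\Sigma_m(f) \lesssim |\Sigma_0(f')|$ up to a negligible error.
\end{lemma}

\begin{proof}
Take $\chi(a)$ to be a fixed real bump function evaluated at $a/(P^C H^{+})$. Similarly, let $\chi_1$ be a nonnegative smooth majorant of the indicator function of $\BB(P^C H_1)$. Fix an even function $p \in C_c^{\infty}(\R^d)$ with $\widehat{p} \geq 0$ and $\widehat{p}(0) > 0$, and put $L = H^{-}/P^{C + 1}$. Then $\widehat{p}(L\theta) \gg 1$ on $\BB^{-}$. Since $\overline{G_h(b)} = G_{-h}(b)$,
\[N(L) \int_{\R^d} \left|\widehat{\chi G_h}(\theta)\right|^2 \widehat{p}(L\theta) \, d\theta = \sum_{a,b} G_h(a) G_{-h}(b) \chi(a) \chi(b) p\left(\frac{b - a}{L}\right).\]
So the right-hand side of \eqref{CS} is $\lesssim \Sigma_0(f')$, where
\[f'(h_1,h_2,h_3) = \chi_1(h_1) \, \chi\left(\frac{h_3 - h_2}{2}\right) \chi\left(\frac{h_3 + h_2}{2}\right) p\left(\frac{h_2}{L}\right).\]
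This is tame at the required scale.
\end{proof}

\subsection{Proof of Proposition \ref{quadprop}}

Permute the arguments so that $N(H_1)$ is the least of the three norms. Then $N(H_1) \leq T^{2/3}$. From the definition of a scale,
\begin{equation}
\label{Hpm}
H_v^{-} \geq \frac{T_v}{H_{1,v}}, \qquad H_v^{+} \geq T_v^{1/2}.
\end{equation}
Put $Q = T^{\delta_1/4}$.

Suppose first that $N(H_1) \leq Q$. We use \eqref{bilinear} with $\chi = 1$, and Proposition \ref{shiftprop} with $K = H_1$; the latter covers $\BB^{-}$ by \eqref{Hpm}. We have $\|\omega^2\|_2^2 \lesssim T$ and $N(H^{-}) \leq T$. So replacing every $\widehat{G_h}$ by $1_{h = 0} \, \widehat{\omega^2}$ incurs an error
\[\lesssim \frac{1}{T} \left(Q T^{1 - \delta_1} + T^{1/2} \left(Q T^{1 - \delta_1}\right)^{1/2}\right) \ll T^{-3\delta_1/8}.\]
What remains is $1_{m = 0} I_1(f)$, up to a negligible error. By \eqref{Itrivial} and \eqref{Hpm}, $I_2(f)$ and $I_3(f)$ are $\lesssim Q/T$. This settles the first case.

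Suppose now that $N(H_1) > Q$. Then each $I_i(f) \lesssim 1/Q$, and we must bound $\Sigma_m(f)$. Lemma \ref{sortlemma} takes us to the scale $(H_1,H^{-},H^{+})$. We apply it a second time, now holding the middle argument fixed and sorting the outer two. The largest of the three entries at $v$ is $T_v$, so we arrive at a function $f''$ that is tame at the scale
\[\left(\min\{H_1,H^{+}\}, \ H^{-}, \ \bT\right).\]
By \eqref{Hpm}, the first two vectors have norms at least $N(H_1)^{1/2}$ and $T^{1/3}$ respectively, so both norms are at least $Q^{1/2}$. The product of these two vectors is $\bT$. After interchanging them if necessary, the scale is $(K,\bT/K,\bT)$ with
\[Q^{1/2} \leq N(K) \leq T^{1/2}.\]
Now \eqref{CS} with $\chi = 1$ and Proposition \ref{shiftprop} give
\[\Sigma_0(f'') \lesssim \frac{1}{T N(K)} \left(T + N(K) T^{1 - \delta_1}\right) \ll Q^{-1/2} = T^{-\delta_1/8}. \qed\]

\section{Proof of Proposition \ref{Wickprop}: the Three Pairings}
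\label{Wicksect}

By Lemma \ref{upperlemma} and H\"{o}lder's inequality, replacing $\phi$ by $\phi^{\flat}$ changes the left-hand side of Proposition \ref{Wickprop} by $O(Z^C T^{\e} P^{-1/8})$. Every frequency $n$ that occurs in $\phi^{\flat}$ on the support of $\Psi$ has $\omega(n) = 1$. So
\begin{equation}
\label{opened}
\int_{\Hb^d} \Psi(z) \phi^{\flat}(z)^2 \phi^{\flat}(z + s)^2 \, d\nu(z) = \sum_{m \in \Lambda} \Sigma_m(J_m),
\end{equation}
where
\[J_m(h_1,h_2,h_3) = e(s \cdot h_1) \int \int \Psi(x + iy) e(m \cdot x) \prod_{j = 1}^{4} \prod_v \kappa_v^{\flat}\left(\frac{n_{j,v} y_v}{T_v}\right) dx \, dy.\]
Here $n_1,\ldots,n_4 \in \R^d$ are determined by $h_1 = n_2 + n_3$, $h_2 = n_1 + n_3$, $h_3 = n_1 + n_2$, and $\sum_j n_j = m$. Integration by parts in $x$ shows that the terms with $|m_v| > P^2$ for some $v$ contribute a negligible amount.

\begin{lemma}
\label{kernellemma}
If $C_0$ is sufficiently large and all $|m_v| \leq P^2$, then $J_m$ is a sum of $O((\log T)^d)$ functions, each tame at some scale, and an error that is uniformly negligible on $(\R^d)^3$.
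\end{lemma}

\begin{proof}
We decompose the integrand one place at a time. The factor $e(s \cdot h_1)$ is harmless, as $|s_v| \leq P/T_v$. At a small place, $T_v \lesssim 1$ and $(\kappa_v^{\flat})^{(j)} \ll_j P^{C(j + 1)}$, so no decomposition is needed and we may take the $v$-component of the scale to be $(1,T_v,T_v)$.

Let $v$ be large. We abbreviate $t_v$, $y_v$, and $h_{j,v}$ to $t$, $y$, and $h_j$, and recall that $t = 2\pi T_v$. Put $u_j = n_{j,v} y/T_v$ for $j = 1,2,3$ and $u_4 = -u_1 - u_2 - u_3$. The argument of the fourth Bessel function is $u_4 + m_v y/T_v$. Since $t m_v y/T_v \lesssim 1$, the effect of this shift on the phase in \eqref{WKB} can be absorbed into the amplitude. After fixing the signs of the $u_j$, we are left with boundedly many terms with phase
\[\vartheta = t \sum_{j = 1}^{4} \epsilon_j \Phi(|u_j|), \qquad \epsilon_j \in \{1,-1\}.\]
The amplitudes are supported where all $|u_j| \in [1/(3P), 1 - 1/(3P)]$, and their derivatives of order $k$ in $y$ and the $u_j$ are $O_k(P^{C(k + 1)})$.

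Consider the points $\xi_j = u_j + i \epsilon_j (1 - u_j^2)^{1/2}$ on the unit circle. Their sum is $i\zeta$ with $\zeta$ real, and $y \, \partial \vartheta/\partial y = -t\zeta$ by \eqref{Phiprime}. We have the identity
\[\frac{(\xi_1 + \xi_2)(\xi_1 + \xi_3)(\xi_2 + \xi_3)}{\xi_1 \xi_2 \xi_3} = |\xi_1 + \xi_2 + \xi_3|^2 - 1 = \zeta \left(\zeta - 2\Im(\xi_4)\right),\]
and hence
\begin{equation}
\label{resonance}
|\zeta| \geq \tfrac{1}{6} |\xi_1 + \xi_2| \, |\xi_1 + \xi_3| \, |\xi_2 + \xi_3|.
\end{equation}
The same holds for any three of the four points. Call two of them \emph{opposite} if they lie in opposite quadrants; this depends only on the signs that we have fixed. Always $|\xi_j + \xi_k| \geq |u_j + u_k|$, and $|\xi_j + \xi_k| \gg 1/P$ unless the two points are opposite.

If some three of the points contain no opposite pair, then $|\zeta| \gg P^{-3}$. The integral over $y$ is then negligible by \eqref{parts}, provided that $C_0$ is a sufficiently large absolute constant. Otherwise each quadrant contains as many points as the opposite one. After permuting the indices $1,2,3$, there are two possibilities. In both, $g$ denotes a smooth function of $y$ and the $u_j$ whose derivatives of order $k$ are $O_k(P^{C(k + 1)})$ on the support of the amplitude.

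\emph{One point lies in each quadrant, with $\xi_2$ opposite $\xi_3$ and $\xi_1$ opposite $\xi_4$.} Then $\vartheta/t$ is a sum of two first differences of $\Phi$ with step $h_1 y/T_v$, so that $\vartheta = h_1 g$. By \eqref{resonance}, $|\partial \vartheta/\partial y| \gtrsim |h_1|$. So the integral over $y$ is negligible unless $h_1 \lesssim 1$. We impose this by a smooth cutoff, and the $v$-component of the scale is $(1,T_v,T_v)$.

\emph{The points $\xi_1,\xi_2$ lie in one quadrant and $\xi_3,\xi_4$ in the opposite one.} Then $\vartheta/t$ is a second difference of $\Phi$ with steps $h_1 y/T_v$ and $h_2 y/T_v$, so that $\vartheta = h_1 h_2 g/T_v$. By \eqref{resonance}, $|\partial \vartheta/\partial y| \gtrsim |h_1 h_2|/T_v$. So the integral is negligible unless $h_1 h_2 \lesssim T_v$. We partition $h_1$ smoothly into dyadic ranges $|h_1| \asymp H \in [1,T_v]$, where the first range includes all smaller $h_1$ and the last includes all larger ones. In each range, we may impose $h_2 \lesssim T_v/H$ by a smooth cutoff. The $v$-component of the scale is $(H,T_v/H,T_v)$.

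Once these cutoffs are in place, $\vartheta$ and its rescaled derivatives satisfy the bounds in the definition of tameness. The lemma follows by differentiating under the integral sign.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Wickprop} assuming Proposition \ref{shiftprop}]
By Lemma \ref{kernellemma} and Proposition \ref{quadprop}, the right-hand side of \eqref{opened} equals
\[I_1(J_0) + I_2(J_0) + I_3(J_0) + O\left(P^C T^{-\delta_1/8}\right).\]
As $C$ does not depend on $\beta$, the error is $O(1/P)$ for sufficiently small $\beta$. Define $\Theta^{\flat}$ as we defined $\Theta$, but with $\kappa_v^{\flat}$ in place of $\kappa_v$. The integrals over $a$ and $b$ in $I_i(J_0)$ separate, and we find that
\[I_1(J_0) = \int \Psi \, \Theta^{\flat}(0)^2 \, d\nu, \qquad I_2(J_0) = I_3(J_0) = \int \Psi \, \Theta^{\flat}(s/y)^2 \, d\nu.\]
Finally, $\Theta^{\flat} = \Theta + O(T^{\e} P^{-1/2})$ by the bounds in Appendix \ref{Besselsect}.
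\end{proof}

\section{Proof of Proposition \ref{shiftprop}: Shifted Convolution Sums}
\label{shiftsect}

In this section, we assume Proposition \ref{momentprop}.

\subsection{Bounds for the Archimedean Integrals}

Fix a real place $v$. Let $W_m$, for even $m$, be an orthonormal basis of weight vectors in the Kirillov model of $\pi_v$. Let $W$ be a unit vector of weight $k$ in the Kirillov model of $\sigma_v$. Write $I_v(m,k)$ for the local integral in the Watson--Ichino formula attached to $W_m$, $\overline{W_{m - k}}$, and $\overline{W}$.

\begin{lemma}
\label{locallemma}
Uniformly in $k$,
\[\sum_m \frac{I_v(m,k)}{1 + m^2/T_v^2} \ll T_v^{\e} c_v(\sigma)^{-1 + \e}.\]
\end{lemma}

\begin{proof}
Here $\e \in (0,1/4)$ is fixed. Let $\mathcal{Z}(s) = \int_{\R^{\times}} |W(y)|^2 |y|^{s - 1} \, d^{\times} y$, so that $\mathcal{Z}(1) = 1$. The absolute value of the Whittaker function of a weight vector is right $\SO(2)$-invariant. So $\pi^{-s} \Gamma(s) \mathcal{Z}(s)$ is, up to a constant, the Rankin--Selberg integral of $W$ and $\overline{W}$ against the Gaussian. The local functional equation \cite{Jac72} gives
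\[\pi^{s - 1} \Gamma(1 - s) \mathcal{Z}(1 - s) = \pm \gamma(s,\sigma_v \otimes \widetilde{\sigma}_v) \, \pi^{-s} \Gamma(s) \mathcal{Z}(s).\]
If $\sigma_v$ is tempered, then $\mathcal{Z}(s)$ converges for $s > 0$. Stirling's formula and H\"{o}lder's inequality give
\[\mathcal{Z}(\e) \ll c_v(\sigma)^{-1 + 2\e} \mathcal{Z}(1 - \e) \leq c_v(\sigma)^{-1 + 2\e} \mathcal{Z}(\e)^{\frac{\e}{1 - \e}},\]
whence $\mathcal{Z}(\e) \ll c_v(\sigma)^{-1 + \e}$. If $\sigma_v$ is not tempered, then $c_v(\sigma) \asymp 1$ and $\mathcal{Z}(s)$ converges for $s > 7/32$. The same argument gives $\mathcal{Z}(1/4) \ll \mathcal{Z}(3/4) \leq \mathcal{Z}(1/4)^{1/3}$, whence $\mathcal{Z}(1/4) \ll 1$. In either case,
\begin{equation}
\label{Wbound}
\int_{|y| \leq 1} |W(y)|^2 |y|^{-\e} \, d^{\times} y + \int_{|y| > 1} |W(y)|^2 |y|^{-1} \, d^{\times} y \ll c_v(\sigma)^{-1 + \e}.
\end{equation}
Applied to $\pi_v$, the tempered case gives $\int |W_m(y)|^2 |y|^{\e - 1} \, d^{\times} y \ll T_v^{-1 + \e}$.

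Now split the integral in \eqref{linearised} at $|y| = 1$. By the Cauchy--Schwarz inequality, the square of the part with $|y| \leq 1$ is $O(T_v^{-1 + \e} c_v(\sigma)^{-1 + \e})$ for each $m$, and $\sum_m (1 + m^2/T_v^2)^{-1} \ll T_v$. By Bessel's inequality, the sum over all $m$ of the squares of the parts with $|y| > 1$ is at most the second integral in \eqref{Wbound}.
\end{proof}

\subsection{A Sobolev Inequality}

We use the notation of Appendix \ref{normsect}. Let $\mathcal{V}$ be the space of smooth vectors in $\pi_{\infty} \otimes \overline{\pi_{\infty}}$, realised in the Kirillov model as functions $w(y,y')$. The map $W \otimes \overline{W'} \mapsto \varphi_W \overline{\varphi_{W'}}$ extends continuously to a map $w \mapsto F_w$ from $\mathcal{V}$ to rapidly decaying functions on $\PGL_2(F) \backslash \PGL_2(\A_F)/U$. Let $F_w^0$ be $F_w$ minus its projection onto the one-dimensional spectrum. By \eqref{Whittaker} and \eqref{mean},
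\begin{equation}
\label{Fw0}
F_w^0(1) = \sum_{n,n' \neq 0} \frac{\lambda(n) \overline{\lambda(n')} \varsigma(nn')}{N(nn')^{1/2}} w(n,n') - \int w(y,y) \, d^{\times} y.
\end{equation}

Fix a basis of $\mathfrak{sl}_2(\R)$ and a large integer $A$. Given $K$ as in \eqref{Kcond}, define
\[\Sob(w)^2 = \sum_{\DD_1, \DD} \|\DD_1 \DD w\|^2.\]
Here $\DD$ runs over products over $v$ of monomials of degree at most $2A$ in the basis elements at $v$ divided by $K_v$, acting diagonally. Similarly, $\DD_1$ runs over products over $v$ of monomials of degree at most $1$ in the basis elements at $v$ divided by $T_v$, acting on the first factor only.

\begin{lemma}
\label{Sobolevlemma}
If $A$ is sufficiently large in terms of $F$, then for all $w \in \mathcal{V}$,
\[|F_w^0(1)|^2 \ll N(K) T^{1 - \delta_1 + \e} \Sob(w)^2.\]
\end{lemma}

\begin{proof}
Choose an orthonormal basis of the $U$-fixed vectors in $\sigma$ consisting of pure tensors that are weight vectors. There are $O(1)$ of them of each weight $k = (k_v)$. For such a vector $u$, only the components of $w$ along the vectors $W_m \otimes \overline{W_{m - k}}$ contribute to $\langle F_w, u \rangle$. The Cauchy--Schwarz inequality in $m$, together with \eqref{Ichino} and Lemma \ref{locallemma}, gives
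\[|\langle F_w, u \rangle|^2 \ll \frac{T^{\e} \LL(\sigma)}{c(\sigma)^{1 - \e}} \sum_{\DD_1} \|\DD_1 w\|^2.\]
The standard positive elliptic operator $\Delta_v$ of order two on $\SL_2(\R)$ acts on $u$ by a scalar $\mu_v \geq 0$ with $1 + \mu_v \asymp c_v(\sigma)^2 + k_v^2$. We apply the last bound to $\prod_v (1 + \Delta_v/K_v^2)^A w$ and obtain
\begin{equation}
\label{coefficient}
|\langle F_w, u \rangle|^2 \ll \frac{T^{\e} \LL(\sigma)}{c(\sigma)^{1 - \e}} \prod_v \left(1 + \frac{c_v(\sigma)^2 + k_v^2}{K_v^2}\right)^{-2A} \Sob(w)^2.
\end{equation}

Let $(w_i)$ be a sequence that is orthonormal for $\Sob$ and spans a dense subspace of $\mathcal{V}$. Then $\sum_i |\langle F_{w_i}, u \rangle|^2$ is the square of the $\Sob$-norm of the functional in \eqref{coefficient}. By Parseval's identity, after summing over $k$,
\[\sum_i \|F_{w_i}^0\|_2^2 \ll T^{\e} N(K) \int \frac{\LL(\sigma)}{c(\sigma)^{1 - \e}} \prod_v \left(1 + \frac{c_v(\sigma)}{K_v}\right)^{1 - 4A} d\sigma.\]
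By \eqref{subconvex} and \eqref{Weyl}, those $\sigma$ with $c_v(\sigma) > T^{\delta_1} K_v$ for some $v$ contribute $O(1)$ once $A$ is large in terms of $\delta_1$ and $d$. Proposition \ref{momentprop} bounds the rest by $O(N(K) T^{1 - \delta_1 + \e})$.

For $g \in \SL_2(\R)^d$, the $\Sob$-norm of the functional $w \mapsto F_w^0(g)$ has square $\sum_i |F_{w_i}^0(g)|^2$. The adjoint action preserves the spans of the operators $\DD$ and $\DD_1$ degree by degree. So $\Sob(gw) \asymp \Sob(w)$ for $g$ in a fixed compact neighbourhood $\mathcal{N}$ of the identity, uniformly in $K$ and $\pi$. It follows that
\[\sum_i |F_{w_i}^0(1)|^2 \ll \int_{\mathcal{N}} \sum_i |F_{w_i}^0(g)|^2 \, dg \ll \sum_i \|F_{w_i}^0\|_2^2. \qedhere\]
\end{proof}

\subsection{The Choice of Test Vector}

\begin{proof}[Proof of Proposition \ref{shiftprop} assuming Proposition \ref{momentprop}]
For $h \in \Lambda \cap \BB(P^C K)$, let $b_h \in L^2(\R^d)$ have Fourier transform supported in $\BB(P^C K/\bT)$, with $\sum_h \|b_h\|_2^2 = 1$. By duality, it suffices to show that
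\begin{equation}
\label{dual}
\sum_h \sum_a G_h(a) b_h(a) - \int_{\R^d} \omega(a)^2 b_0(a) \, da \lesssim \left(N(K) T^{1 - \delta_1}\right)^{1/2}.
\end{equation}
Fix $\varrho \in C_c^{\infty}(\R^d)$ with $\varrho(0) = 1$ whose translates by $\Lambda$ have disjoint supports, and put
\[w(y,y') = \varsigma(yy') N(yy')^{1/2} \omega(y) \omega(y') \sum_h \varrho(y - y' - h) \, b_h\left(\frac{y + y'}{2}\right).\]
This is smooth and compactly supported in $(\R^{\times})^{2d}$, so it lies in $\mathcal{V}$. By \eqref{Fw0}, the left-hand side of \eqref{dual} is $F_w^0(1)$. In view of Lemma \ref{Sobolevlemma}, it remains to check that $\Sob(w) \lesssim 1$.

We have $\|w\| \ll 1$. At the place $v$, use the coordinates $l = y_v - y_v'$ and $a = (y_v + y_v')/2$. On the support of $w$, we have $l \lesssim K_v$, $a \lesssim T_v$, and $1/y_v, 1/y_v' \lesssim 1/T_v$. In the $L^2$-norm, each application of $\partial_l$ costs a factor $\lesssim 1$. Each application of $\partial_a$ costs $\lesssim K_v/T_v$, by the assumption on $\widehat{b_h}$. By \eqref{Kirillov}, the diagonal action of the Lie algebra is through linear combinations of
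\[l, \qquad l \partial_l + a \partial_a, \qquad l \partial_l^2 + 2a \partial_a \partial_l + \frac{l}{4} \partial_a^2 - \left(\frac{1}{4} + t_v^2\right) \frac{l}{y_v y_v'}.\]
Each of these costs $\lesssim K_v$. The action on the first factor is through
\[y_v, \qquad y_v \partial_{y_v}, \qquad y_v \partial_{y_v}^2 + \left(\frac{1}{4} + t_v^2\right) \frac{1}{y_v},\]
where $\partial_{y_v} = \partial_l + \partial_a/2$, and each of these costs $\lesssim T_v$. Differentiating the coefficients of these operators costs no more than differentiating $w$, so the estimates may be iterated. The number of iterations depends only on $F$, and so $\Sob(w) \lesssim 1$.
\end{proof}

\section{The First Moment over Lopsided Boxes}
\label{firstsect}

\begin{proposition}
\label{firstprop}
There is a constant $A_0$, depending only on $F$ and $\nf$, with the following property. Let $K_v \geq 1$, put $T_v' = \max\{T_v,K_v\}$, and suppose that $N(K)^2 \geq A_0 N(T')$. Then
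\[\int\limits_{c_v(\sigma) \leq K_v \text{ for all } v} \frac{\left|L\left(\frac{1}{2},\sigma_E \otimes \Omega\right)\right|}{L^{\ast}(1,\ad \sigma)} \, d\sigma \ll N(K)^2.\]
\end{proposition}

The hypothesis involves only the norms of $K$ and $T'$, not their shapes. We use Waldspurger's formula in the form given in Appendix \ref{periodsect}. Only finitely many fields $E$ and quaternion algebras $D$ occur, so we fix one pair and consider only the $\sigma$ associated to it. Let $\mathrm{G} = D^{\times}/F^{\times}$ and $\TT = E^{\times}/F^{\times}$, as algebraic groups over $F$, and write $[\mathrm{G}]$ and $[\TT]$ for their ad\`{e}lic quotients.

At each real place, identify $\mathrm{G}(F_v)$ with $\PGL_2(\R)$ in such a way that $\TT(F_v)$ is the diagonal torus. Then $\Omega_v(\mathrm{diag}(y,1)) = |y|^{i\tau_v}$ with $|\tau_v| = 2t_v$. Put
\[x_v = -\frac{\tau_v}{2\pi K_v}, \qquad g_0 = \left(\begin{pmatrix} 1 & x_v \\ 0 & 1 \end{pmatrix}\right)_v, \qquad \mathcal{P}(f) = \int_{[\TT]} f(tg_0) \Omega(t) \, dt.\]
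Note that $1 + |x_v| \asymp T_v'/K_v$. Let $\Sob_K(f)^2 = \sum_{\DD} \|\DD f\|^2$, where $\DD$ runs over products over $v$ of monomials of degree at most $2$ in the Lie algebra basis at $v$ divided by $K_v$.

\begin{lemma}
\label{testlemma}
There is an open compact subgroup $U'$ of the finite ad\`{e}lic points of $\mathrm{G}$, depending only on $F$ and $\nf$, with the following property. If $c_v(\sigma) \leq K_v$ for all $v$, then $\sigma^D$ contains a $U'$-fixed vector $f_{\sigma}$ with
\[\Sob_K(f_{\sigma}) \ll 1, \qquad |\mathcal{P}(f_{\sigma})|^2 \gg \frac{N(K)}{N(T')} \frac{\left|L\left(\frac{1}{2},\sigma_E \otimes \Omega\right)\right|}{L^{\ast}(1,\ad \sigma)}.\]
\end{lemma}

\begin{proof}
We choose local vectors and apply \eqref{Waldspurger}, taking the spherical vector outside $S$.

At a finite place of $S$ that splits in $E$, take the Kirillov function that equals $\Omega^{-1}(\mathrm{diag}(y,1))$ on the units and vanishes elsewhere. Its local integral is $\asymp 1$. By the local functional equation, its level is bounded in terms of the conductors of $\sigma$ and $\Omega$.

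At a nonsplit finite place of $S$, the torus is compact, and we take a unit vector on which it acts by $\Omega^{-1}$. The local integral is again $\asymp 1$. In a principal series representation, this vector is the function $\Omega^{-1}$ on the torus, which acts simply transitively on the projective line; its level is therefore bounded in terms of the conductors. Only finitely many other local representations and local characters occur. This gives $U'$.

At a real place, we drop the subscript $v$. For a Kirillov function $W$ supported in $y > 0$, the local integral of $g_0 W$ is
\[\left|\int_0^{\infty} W(y) e^{i\vartheta(y)} \, d^{\times} y\right|^2, \qquad \vartheta(y) = \tau \left(\log y - \frac{y}{K}\right).\]
Fix a nonnegative $b \in C_c^{\infty}((-1/2,1/2))$ with $b(0) = 1$, and a large constant $A_1$.

If $|\tau| > A_1 K^2$, take $W(y) = K^{1/2} b(y - K)$. The phase is stationary at $y = K$, with $|\vartheta''| \asymp |\tau|/K^2$ and no larger higher derivatives. By stationary phase, the local integral is $\asymp K/|\tau| \asymp K/T'$.

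If $|\tau| \leq A_1 K^2$, put $\ell = \max\{1,K^2/T'\}$, so that $\ell \asymp K^2/T'$ and $1 \leq \ell \leq K$. Take
\[W(y) = \left(\frac{K}{\ell}\right)^{1/2} b\left(\frac{y - K}{\ell}\right) e^{-i\vartheta(y)}.\]
The local integral is $\asymp \ell/K \asymp K/T'$, and every derivative of $\vartheta$ is $O(1)$ on the support of $W$.

In both cases, $W$ is supported where $y \asymp K$, and $W$ and each of its derivatives have norm $O(1)$. Since $c_v(\sigma) \leq K$, it follows from \eqref{Kirillov} that a monomial of degree $j$ in the Lie algebra sends $W$ to a vector of norm $O_j(K^j)$.
\end{proof}

\begin{lemma}
\label{geomlemma}
If $A_0$ is sufficiently large, then every smooth $U'$-invariant function $f$ on $[\mathrm{G}]$ satisfies
\[\int_{[\TT]} |f(tg_0)|^2 \, dt \ll \frac{N(K)^3}{N(T')} \Sob_K(f)^2.\]
\end{lemma}

\begin{proof}
Let $\mathcal{U}$ be the product of $U'$ with the balls of radius $c/K_v$ about the identity in $\mathrm{G}(F_v)$, where $c > 0$ is small and fixed. The Sobolev inequality in dimension three, rescaled and applied at each real place, gives
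\[|f(g)|^2 \ll N(K)^3 \sum_{\DD} \int_{\mathcal{U}} |\DD f(gu)|^2 \, du.\]
We put $g = tg_0$, integrate over $t$, and unfold. The left-hand side of the lemma is then bounded by a multiple of $N(K)^3 \Sob_K(f)^2 \sup_g M(g)$, where
\[M(g) = \sum_{\gamma \in \TT(F) \backslash \mathrm{G}(F)} \vol\{t \in \TT(\A_F) : \gamma g \in t g_0 \mathcal{U}\}.\]

We claim that at most one coset contributes. Write $D = E \oplus Ej$, where $j$ normalises $E$ without centralising it, and define
\[\iota(a + bj) = \frac{\nr(bj)}{\nr(a + bj)}.\]
This is a function on $\mathrm{G}$ that is invariant on both sides under $\TT$, and on $\mathrm{G}(F)$ it vanishes only on $\TT(F)$. At a real place, it is minus the product of the off-diagonal entries divided by the determinant.

If $\gamma$ and $\gamma'$ both contribute, then
\[\gamma' \gamma^{-1} \in \TT(\A_F) \, g_0 \, \mathcal{U} \mathcal{U}^{-1} g_0^{-1} \, \TT(\A_F).\]
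The finite places confine $\iota(\gamma' \gamma^{-1})$ to a fixed fractional ideal. At a real place, conjugating a matrix $1 + O(1/K_v)$ by $g_0$ gives off-diagonal entries $O(1/K_v)$ and $O((1 + x_v^2)/K_v)$. So
\[N\left(\iota(\gamma' \gamma^{-1})\right) \ll \prod_v \frac{T_v'^2}{K_v^4} \leq \frac{1}{A_0^2}.\]
For large $A_0$, this forces $\iota(\gamma' \gamma^{-1}) = 0$, which proves the claim.

It follows that $M(g)$ is at most the volume of the set of $t$ with $g_0^{-1} t g_0 \in \mathcal{U} \mathcal{U}^{-1}$. If $t_v = \mathrm{diag}(y,1)$, then the top row of its conjugate is $(y, (y - 1) x_v)$. Hence $|y - 1| \ll 1/(K_v (1 + |x_v|)) \ll 1/T_v'$, and so $M(g) \ll 1/N(T')$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{firstprop}]
Let $f = \int \overline{\mathcal{P}(f_{\sigma})} f_{\sigma} \, d\sigma$ and $\mathcal{M} = \int |\mathcal{P}(f_{\sigma})|^2 \, d\sigma$, where the integrals are over the bounded set of $\sigma$ under consideration. Then $\mathcal{P}(f) = \mathcal{M}$, while $\Sob_K(f)^2 \ll \mathcal{M}$ by orthogonality. Since $[\TT]$ is compact, Lemma \ref{geomlemma} gives $\mathcal{M} \ll N(K)^3/N(T')$. The result now follows from the lower bound in Lemma \ref{testlemma}.
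\end{proof}

\section{Proof of Proposition \ref{momentprop}: the Mixed Moment}
\label{momentsect}

\begin{proof}[Proof of Proposition \ref{momentprop}]
The integrand is nonnegative, so we may enlarge $K$ until $N(K) = T^{1/2}$, keeping $K_v \leq T_v$. Let $\delta_0$ be as in \eqref{subconvex}. We split the integral at $c(\sigma) = T^{\beta_0}$.

By \eqref{subconvex} and \eqref{Weyl}, the range $c(\sigma) \leq T^{\beta_0}$ contributes $O(T^{1 - \delta_0 + C\beta_0})$. We fix $\beta_0 > 0$ so that this is $O(T^{1 - \delta_0/2})$.

In the range $c(\sigma) > T^{\beta_0}$, we have $L(1/2,\sigma) L(1/2,\sigma \otimes \eta)/c(\sigma) \ll T^{-\beta_0 \delta_0}$ by \eqref{subconvex}. Proposition \ref{firstprop} applies to the vector $T^{\delta_1} K$, since
\[N(T^{\delta_1} K)^2 = T^{1 + 2d\delta_1}, \qquad \prod_v \max\{T_v, T^{\delta_1} K_v\} \leq T^{1 + d\delta_1}.\]
This range therefore contributes $O(T^{1 + 2d\delta_1 - \beta_0 \delta_0})$. It remains to take
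\[\delta_1 = \min\left\{\frac{\delta_0}{2}, \frac{\beta_0 \delta_0}{2d + 1}\right\}. \qedhere\]
\end{proof}

\appendix

\section{Automorphic Machinery}
\label{appendix}

\subsection{The Normalisation of Dihedral Forms}
\label{normsect}

Since $\pi$ has a $U$-fixed vector, there are only finitely many possibilities for $E$, and the conductor of $\psi$ is bounded. Every local component of $\pi$ is tempered. At a real place, $\pi_v = \chi_v \boxplus \chi_v^{-1}$ with $\chi_v = \sgn^{a_v} |\cdot|^{it_v}$. We put $\varsigma(y) = \prod_v \sgn(y_v)^{a_v}$.

By strong approximation, the determinant identifies the $\SL_2(\R)^d$-orbits on $\PGL_2(F) \backslash \PGL_2(\A_F)/U$ with a finite group of exponent at most $2$. The indicator function of the identity orbit is the average of $\chi \circ \det$ over the characters $\chi$ of this group. For large $T$, the character $\Omega$ is not quadratic, so $\pi \otimes \chi \cong \pi$ only for $\chi \in \{1,\eta\}$. If $\eta$ is one of these characters, we replace $\varphi$ by $(\varphi + (\eta \circ \det) \varphi)/2$, which does not alter $\phi$. After this, the normalisation of $\phi$ implies that $\|\varphi\|_2 \asymp 1$.

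Write $\varphi$ as the tensor product of the unit spherical vector
\[\varsigma(y) \prod_v \left(\frac{|y_v|}{T_v}\right)^{1/2} \kappa_v\left(\frac{y_v}{T_v}\right)\]
in the Kirillov model of $\pi_{\infty}$ and a vector at the finite places. Let $\varphi_W$ be the form obtained by replacing the former with $W$. Its Whittaker expansion at the identity is
\begin{equation}
\label{Whittaker}
\varphi_W(1) = \sum_{n \in \Lambda \setminus \{0\}} \frac{\lambda(n) \varsigma(n)}{N(n)^{1/2}} W(n),
\end{equation}
with $\lambda$ as in \eqref{Fourier}. The restriction of $\pi_{\infty}$ to $\SL_2(\R)^d$ is irreducible. So for the invariant probability measure,
\begin{equation}
\label{mean}
\int_{\Gamma \backslash \SL_2(\R)^d} \varphi_W \overline{\varphi_{W'}} = \int_{(\R^{\times})^d} W(y) \overline{W'(y)} \, d^{\times} y, \qquad d^{\times} y = \frac{dy}{N(y)}.
\end{equation}
The bound in \eqref{lambdabound} follows from temperedness, the Rankin--Selberg formula for $\|\varphi\|_2$ \cite[Section 2.2]{MV10}, and the classical lower bound $L(1,\ad \pi) = L(1,\eta) L(1,\Omega) \gg T^{-\e}$.

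\subsection{Bessel Functions and Oscillatory Integrals}
\label{Besselsect}

We use the uniform asymptotic expansions of $K_{it}$ \cite{Bal67}; see also \cite[Section 2]{Ki23}. For all $t_v \geq 0$ and some absolute $c > 0$,
\begin{equation}
\label{Besselcrude}
\kappa_v(u) \ll T_v^{1/6} \log\left(2 + \frac{1}{|u|}\right), \qquad \kappa_v(u) \ll e^{-cT_v |u|} \quad \text{for $|u| \geq 2$.}
\end{equation}
Together with Bessel's differential equation, this gives $\kappa_v^{(j)}(u) \ll_j P^{C(j + 1)}$ when $t_v \lesssim 1$ and $|u| \geq 1/(2P)$.

Suppose that $t_v > T^{\e}$, and put $\Delta_0 = t_v^{-2/3} T^{\e/10}$. Then $\kappa_v(u)$ is negligible for $|u| > 1 + \Delta_0$. For $0 < |u| < 1 - \Delta_0$, up to a negligible error,
\begin{equation}
\label{WKB}
\kappa_v(u) = \sum_{\pm} a_{\pm}(u) e^{\pm it_v \Phi(|u|)}, \qquad (u \partial_u)^j a_{\pm}(u) \ll_j (1 - |u|)^{-\frac{1}{4} - j},
\end{equation}
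where
\begin{equation}
\label{Phiprime}
\Phi(u) = \operatorname{arcosh} \frac{1}{u} - \sqrt{1 - u^2}, \qquad u \Phi'(u) = -\sqrt{1 - u^2}.
\end{equation}
Spherical functions are bounded by $1$ in absolute value, and the standard estimate for Legendre functions gives
\begin{equation}
\label{spherical}
\Theta(s) \ll (1 + T_v |s_v|)^{-1/2} \quad \text{whenever $|s_v| \leq 1$.}
\end{equation}

Finally, let $w$ be supported in an interval $I$. Suppose that on $I$, we have $w^{(j)} \ll_j A \ell^{-j}$ for $j \geq 0$, $|\vartheta'| \gg B$, and $\vartheta^{(j)} \ll_j B \ell^{1 - j}$ for $j \geq 2$. Repeated integration by parts (cf.~\cite[Lemma 8.1]{BKY13}) gives
\begin{equation}
\label{parts}
\int w(y) e^{i\vartheta(y)} \, dy \ll_k |I| A (B\ell)^{-k} \quad \text{for all $k \geq 0$.}
\end{equation}

\subsection{The Kirillov Model}

Consider a generic irreducible unitary representation of $\PGL_2(\R)$ with Casimir eigenvalue $1/4 + t^2$. Its Kirillov model contains $C_c^{\infty}(\R^{\times})$, its inner product is that of $L^2(\R^{\times},d^{\times} y)$, and a basis of the Lie algebra acts by
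\begin{equation}
\label{Kirillov}
2\pi i y, \qquad y \partial_y, \qquad \frac{i}{2\pi} \left(y \partial_y^2 + \frac{\frac{1}{4} + t^2}{y}\right).
\end{equation}

\subsection{Period Formul\ae{}}
\label{periodsect}

Let $S$ be a fixed finite set of places containing the real places and all ramified places. Every local component of $\sigma$ is $7/64$-tempered \cite{BB11}. In particular, the Euler factors at the finite places of $S$ of all the $L$-values below are $\asymp 1$. Eisenstein series are normalised by the norm of the inducing vector.

The Watson--Ichino formula \cite[Theorem 1.1]{Ich08} concerns the integral of a product of three cusp forms that are unit pure tensors. Up to a constant, its absolute square is the central triple product $L$-value, divided by the three adjoint $L$-values at $1$, times the local integrals over $\PGL_2$ of products of three matrix coefficients at the places of $S$. The analogue with one Eisenstein series follows by unfolding \cite[Section 4.4]{MV10}. At a finite place, the local integral is $O(1)$ for vectors of bounded level, by the decay of matrix coefficients. So in the notation of Section \ref{shiftsect},
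\begin{equation}
\label{Ichino}
\left|\left\langle \varphi_{W_m} \overline{\varphi_{W_{m - k}}}, u \right\rangle\right|^2 \ll T^{\e} \LL(\sigma) \prod_v I_v(m_v,k_v).
\end{equation}
At a real place, we realise the second vector in the induced model. Then \cite[Lemma 3.4.2]{MV10} gives, with an absolute constant $c$,
\begin{equation}
\label{linearised}
I_v(m,k) = c \left|\int_{\R^{\times}} W_m(y) \overline{W(y)} \chi_v(y) |y|^{-1/2} \, d^{\times} y\right|^2.
\end{equation}
For complementary series $\sigma_v$, both sides converge absolutely and the identity persists by analytic continuation.

Suppose next that $L(1/2,\sigma_E \otimes \Omega) \neq 0$. By the theorem of Tunnell \cite{Tun83} and Saito \cite{Sai93}, there is a quaternion algebra $D \supset E$ such that $\sigma$ has a Jacquet--Langlands transfer $\sigma^D$, each of whose local components admits a nonzero functional transforming under the torus by $\Omega^{-1}$. The algebra $D$ is split outside $S$, and also at the real places, since these split in $E$. Waldspurger's formula \cite{Wal85} states that for a pure tensor $f \in \sigma^D$ whose components outside $S$ are unit spherical vectors,
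\begin{equation}
\label{Waldspurger}
\left|\int_{[\TT]} f(t) \Omega(t) \, dt\right|^2 \asymp \frac{\left|L\left(\frac{1}{2},\sigma_E \otimes \Omega\right)\right|}{L^{\ast}(1,\ad \sigma)} \prod_{v \in S} \int_{\TT(F_v)} \langle t f_v, f_v \rangle \Omega_v(t) \, dt.
\end{equation}
For Eisenstein $\sigma$, the algebra $D$ is split and this is Hecke's integral formula \cite{Wie85}. At a place that splits in $E$, the local integral is the absolute square of the integral of the Kirillov function of $f_v$ against $\Omega_v(\mathrm{diag}(y,1))$.

\subsection{Subconvexity Estimates}

Michel and Venkatesh \cite[Theorem 1.1]{MV10} prove that central values on $\GL_1$ and $\GL_2$ over a fixed number field are bounded by the analytic conductor to a fixed power less than $1/4$. The analytic conductors of $\sigma$ and $\sigma \otimes \eta$ are $O(c(\sigma)^2)$, and that of $\sigma_E \otimes \Omega$ is $O((T c(\sigma))^4)$. So there is an absolute $\delta_0 \in (0,1)$ such that
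\begin{equation}
\label{subconvex}
L\left(\tfrac{1}{2},\sigma\right) L\left(\tfrac{1}{2},\sigma \otimes \eta\right) \ll c(\sigma)^{1 - \delta_0}, \qquad L\left(\tfrac{1}{2},\sigma_E \otimes \Omega\right) \ll (T c(\sigma))^{1 - \delta_0}.
\end{equation}
We also use the crude bound
\begin{equation}
\label{Weyl}
\int_{c(\sigma) \leq Y} \frac{d\sigma}{L^{\ast}(1,\ad \sigma)} \ll Y^C \qquad (Y \geq 1),
\end{equation}
which follows from Weyl's law and the standard polynomial lower bounds for $L^{\ast}(1,\ad \sigma)$.

\end{document}
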